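# Optimal Compact Routing for Minor-Free Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

A routing scheme gives every vertex of a weighted graph a table and a label, so that packets can be forwarded by local decisions. Its size is the largest number of bits in a table, a label or a packet header. Its stretch is the worst ratio between the length of a route and the distance between its endpoints. Every scheme has size $\Omega(\log n)$, and this is attained for trees and for doubling graphs. For planar graphs, Thorup (2004) obtained stretch $1+\varepsilon$ with size $O(\varepsilon^{-1}\log^2 n)$. To our knowledge, no published scheme improves this dependence on $n$, even for unweighted planar graphs and constant stretch.

We close the gap. Every $K_r$-minor-free graph with polynomially bounded weights admits a routing scheme with stretch $1+\varepsilon$ and size $\varepsilon^{-O(r)}\log n$, in the model with designer ports and rewritable headers. The scheme is built on the tree-ordered nets that Filtser et al. introduced for padded decompositions. Their packing property lets a label spend an amortized constant number of bits per distance scale. We then show how to route in all the resulting forests with a constant number of words per vertex.

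## 1 Introduction

A router that forwards every packet along a shortest path may need memory linear in the size of the network. Compact routing asks how much memory can be saved by allowing slightly longer routes [PU89]. In general graphs, constant stretch requires tables of polynomial size. Much attention has therefore gone to structured families, and to planar graphs in particular [FJ89].

Formally, a (labeled) *routing scheme* for a weighted graph $G=(V,E,w)$ numbers the edges at each vertex $y$ by *ports* $1,\dots,\deg(y)$, and assigns $y$ a *table* and a *label*. A source $u$ computes a *header* from its own table and the label of the destination $v$. A vertex holding the packet inspects only its table and the header. It then either accepts the packet, or rewrites the header and forwards the packet through a port. The scheme has *stretch* $t$ if the packet is always accepted at $v$ after traveling at most $t\cdot d_G(u,v)$. Its *size* is the maximum bit length of a table, label or header. Labels must be distinct, so the size is $\Omega(\log n)$.

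Thorup and Zwick [TZ01] and Fraigniaud and Gavoille [FG01] achieved size $O(\log n)$ for trees. For planar graphs with polynomially bounded weights, Thorup [Tho04] achieved stretch $1+\varepsilon$ and size $O(\varepsilon^{-1}\log^2 n)$. Abraham and Gavoille [AG06] extended his approach to minor-free graphs, with polylogarithmic size. Recently, Elkin and Shabat [ES26] gave improved tradeoffs for path-separable graphs, again using at least logarithmically many trees. These schemes pay one word for each tree containing a vertex.

For doubling graphs, Chang, Conroy, Le, Solomon and Than [CCLST25] reached the optimal size $O(\log n)$. This leaves the following question.

**Question 1.** *Do planar graphs, and more generally minor-free graphs, admit routing schemes with stretch $1+\varepsilon$ and size $O(\log n)$?*

We answer it in the affirmative.

**Theorem 2.** *Let $r\ge 3$ and $\varepsilon\in(0,\frac12]$. Every $n$-vertex $K_r$-minor-free graph with edge weights in $[1,\Phi]$ admits a routing scheme with stretch $1+\varepsilon$ and size $\varepsilon^{-O(r)}\cdot\log(n\Phi)$. For fixed $r$ and $\varepsilon$, it can be constructed in polynomial time.*

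Under the usual convention that a distance fits in a word, every table, label and header consists of $O_{r,\varepsilon}(1)$ words. For $\Phi=\mathrm{poly}(n)$ the dependence on $n$ is optimal.

The proof uses both freedoms of the model: we choose the port numbers, and we rewrite headers. With adversarial ports, even exact routing in trees needs $\Omega(\log^2 n/\log\log n)$ bits [FG02].

**Tree Covers.** Minor-free metrics can be covered with stretch $1+\varepsilon$ by constantly many trees [CCLMST23, CCLMST24], and with constant stretch by three trees [LPTT26]. These trees are not subgraphs of $G$, so a packet cannot follow their edges. A cover by constantly many *spanning* trees would answer Question 1, and this is the approach of [CCLST25] for doubling graphs. We know of no such cover for planar graphs, and we do not construct one. We keep logarithmically many forests and reduce the cost of each from a word to $O(1)$ amortized bits.

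**Tree-Ordered Net.** Our forests come from a notion of Filtser, Friedrich, Isaac, Kumar, Le, Mallek and Zeif [FFI+25]. They observed that a graph with no sparse net may still have one that is sparse relative to a tree order, where each center is confined to its descendants.

A *tree order* on $G$ is given by a rooted tree and a map $\varphi$ from $V$ to its nodes. We write $u\preceq v$ if $\varphi(v)$ is an ancestor of $\varphi(u)$, possibly equal to it. The endpoints of every edge must be comparable. As in the semi-tree orders of [FFI+25], $\varphi$ need not be injective. The *domain* $\mathrm{dom}(x)$ is the subgraph induced by $\{u: u\preceq x\}$.

**Definition 3** ([FFI+25]). A *$(\tau,\alpha,\Delta)$-tree-ordered net* is a tree order together with a set $N\subseteq V$ such that every $v\in V$ satisfies:

- *Covering.* Some $x\in N$ with $v\preceq x$ has $d_{\mathrm{dom}(x)}(v,x)\le\Delta$.
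- *Packing.* At most $\tau$ points $x\in N$ with $v\preceq x$ have $d_{\mathrm{dom}(x)}(v,x)\le\alpha\Delta$.

In [FFI+25], such nets are built with $\alpha=3$ for graphs of bounded tree-partition width. We need $\alpha\approx1/\varepsilon$ and minor-free graphs. In Section 5 we derive this from the buffered cop decomposition of [CCLMST24], following a counting argument of Filtser [Fil24].

**Lemma 4.** *For all $\alpha\ge1$ and $\Delta>0$, every $K_r$-minor-free graph has a $((34\alpha)^{r+1},\alpha,\Delta)$-tree-ordered net, computable in polynomial time.*

**Routing in Many Forests.** Let $L=\lceil\log(4n\Phi)\rceil$. The nets give a constant number of forests at each scale $2^0,\dots,2^L$. Our main technical lemma, proved in Section 4, routes in all of them with a single table of $O(L)$ bits.

**Lemma 5.** *Let $k\ge2$ be an integer, and suppose that $G$ has an orientation with out-degree at most $k$. Let $\mathcal F$ be a family of rooted forests in $G$ such that:*

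- *every forest has a scale $j\in\{0,\dots,L\}$, and uses only edges of weight at most $2^j$;*
- *there are at most $k$ forests of each scale;*
- *every forest $F$ has vertex masses $\mu_F\ge1$, and each of its trees has total mass at most $2^{kL}$.*

*Then one can efficiently choose ports, tables of $\mathrm{poly}(k)\cdot L$ bits, and addresses with the following properties. Let $T$ be a tree of a scale-$j$ forest $F$, let $x$ be its root, and let $t\in T$.*

1. *The address of $t$ in $F$ has $O\big(1+\log\frac{\mu_F(T)}{\mu_F(t)}\big)$ bits.*
2. *Given the name of $F$, a packet at $t$ can ascend to $x$. Given also the address of $t$, a packet at $x$ can descend to $t$.*
3. *Each such trip uses a header of $\mathrm{poly}(k)\cdot L$ bits and has length at most $(1+\frac{12}{k})\,d_T(x,t)+\frac{16}{k}2^j$.*

A label must hold addresses at every scale, so we choose masses that make the address lengths telescope. The root of each tree inherits, at a higher scale, the entire mass of its tree. This counts a vertex several times. By the packing property, however, the total mass grows by only a constant factor per scale, which costs $O(1)$ bits.

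**Related Techniques.** Several ingredients are borrowed. Heavy paths with short codes for light edges come from [TZ01, FG01], and landmarks along shortest paths from [Tho04]. Storing the data of an edge at its tail in a low out-degree orientation goes back to [KNR92]. Approaching a destination through ever closer proxies, and making detours to read information stored nearby, are familiar from routing in doubling graphs [Sli07, KRX16].

## 2 Preliminaries

**Graphs.** We consider connected simple undirected graphs $G=(V,E,w)$ with $n\ge2$ vertices and weights in $[1,\Phi]$. Vertices have identifiers of $O(\log n)$ bits. We write $d_H$ for the distance in a subgraph $H$, and $B_H(v,R)$ for the closed ball. Logarithms are base 2. All distances in $G$ are at most $2^{L-2}$. A positive integer $z$ has a self-delimiting code of $O(1+\log z)$ bits, and we use such codes throughout.

Every $K_r$-minor-free graph has a vertex of degree at most $2^r$ [Mad67]. Removing such vertices one at a time gives an orientation with out-degree at most $2^r$.

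**Tree Orders.** We use the following fact from [FFI+25].

**Observation 6.** *If $G[S]$ is connected, then $S\subseteq\mathrm{dom}(z)$ for some $z\in S$.*

*Proof.* Take $z\in S$ with $\varphi(z)$ of minimum depth. An edge leaving $\mathrm{dom}(z)$ ends at a vertex mapped to a proper ancestor of $\varphi(z)$, and $S$ has no such vertex. ∎

### 2.1 From Vertex Memory to Edge Memory

It is convenient to store a bit string, called a *cell*, for every pair $(y,e)$ with $e$ incident to $y$.

**Observation 7.** *Suppose that $G$ has an orientation with out-degree at most $k$, and that cells have at most $B$ bits. With tables and headers of $O(k(B+\log n))$ bits, a packet at $y$ that knows the port of $e$ can read the cell $(y,e)$ and be back at $y$ after traveling at most $2w(e)$.*

*Proof.* The tail of $e$ stores both cells of $e$, the identifiers of both endpoints, and its own port for $e$. If $y$ is the tail, it reads the cell locally. Otherwise the packet crosses $e$ carrying the identifier of $y$. The tail looks up this identifier, copies the cell into the header, and sends the packet back. ∎

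## 3 From Tree-Ordered Nets to Routing

In this section we prove Theorem 2, assuming Lemmas 4 and 5.

Let $c$ be the least integer for which $\delta=2^{-c}$ is at most $\varepsilon/500$. In particular $c\ge4$. Let $\tau=(68/\delta)^{r+1}$. By Lemma 4, $G$ has a $(\tau,2/\delta,\Delta)$-tree-ordered net for every $\Delta>0$.

### 3.1 The Forests

As in the sparse covers of [FFI+25], we grow a ball around each net point inside its domain.

**Lemma 8.** *For every $j\in\{0,\dots,L\}$ there is a collection of rooted trees in $G$, with distinct roots and radius at most $2^j$, such that:*

1. *The collection can be partitioned into at most $\tau$ forests, each consisting of vertex-disjoint trees.*
2. *If $d_G(u,v)\le2^{j-1}$, then some tree $T$, with root $x$, contains $u$ and $v$ and satisfies $d_T(u,x)+d_T(x,v)\le d_G(u,v)+2\delta2^j$.*
3. *Every ball $B_G(v,2^{j-2})$ is contained in some tree.*

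*Proof.* Take a $(\tau,2/\delta,\delta2^j)$-tree-ordered net $N$. For $x\in N$, let $T_x$ be a shortest-path tree from $x$ in $\mathrm{dom}(x)$ that spans $B_{\mathrm{dom}(x)}(x,2^j)$.

Color the points $x\in N$ greedily in order of non-decreasing depth of $\varphi(x)$, giving different colors to intersecting trees. Suppose that $T_x$ meets an earlier tree $T_{x'}$. Then $x$ and $x'$ have a common descendant, so $x\preceq x'$, and $d_{\mathrm{dom}(x')}(x,x')\le2^{j+1}$. By packing at $x$, which also counts $x$ itself, there are at most $\tau-1$ such points $x'$. This proves item 1.

For item 2, let $z$ be the vertex given by Observation 6 for a shortest $u$–$v$ path, and let $x\in N$ cover $z$. The path lies in $\mathrm{dom}(x)$. Hence $d_{\mathrm{dom}(x)}(x,u)\le\delta2^j+d_G(z,u)\le2^j$, and likewise for $v$. Adding the two bounds gives the claim.

For item 3, choose $z$ and $x$ in the same way for the ball. Every vertex of the ball is joined to $z$, inside the ball, by a walk of length at most $2^{j-1}$. So it belongs to $T_x$. ∎

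We call these the *scale-$j$ trees* and *scale-$j$ forests*.

### 3.2 Masses, Proxies and Names

**Masses.** We define $\mu_j:V\to\mathbb N$ for $0\le j\le L+c$. For $j<c$, let $\mu_j\equiv1$. The mass of a scale-$j$ tree is $\mu(T)=\sum_{y\in T}\mu_j(y)$. Set
$$
\mu_{j+c}(x)=\begin{cases}\mu(T)&\text{if $x$ is the root of a scale-$j$ tree $T$,}\\ 1&\text{otherwise.}\end{cases}
$$
Every vertex lies in at most $\tau$ trees of scale $j$. Thus $\mu_{j+c}(V)\le n+\tau\mu_j(V)\le(\tau+1)\mu_j(V)$, and
$$
\mu_j(V)\le n(\tau+1)^{j/c}.\tag{1}
$$

Put $k=\tau$. Then $k\ge\max\{2^r,1/\delta\}$, and by (1) every tree has mass at most $2^{kL}$. We apply Lemma 5 to all our forests, with masses $\mu_j$ at scale $j$.

**Proxies.** Every vertex $v$ has a *proxy* $p_j(v)$ for $0\le j\le L+c$. For $j<c$, let $p_j(v)=v$. Call a scale-$j$ tree a *tree of $v$* if it contains $p_j(v)$. Among the scale-$j$ trees of $v$, *mark* one of maximum mass, and let $p_{j+c}(v)$ be its root. Since $d_G(p_j(v),p_{j+c}(v))\le2^j$, we have
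$$
d_G(v,p_j(v))\le2^{j-c}+2^{j-2c}+\cdots\le2\delta2^j.\tag{2}
$$

Write $\omega_j(v)=\mu_j(p_j(v))$. By the choice of the marked tree, *every* scale-$j$ tree $T$ of $v$ satisfies
$$
\omega_j(v)\le\mu(T)\le\omega_{j+c}(v).\tag{3}
$$

**Names.** The source must recognize the trees that it shares with the destination. Listing the identifiers of all roots would be too expensive, so we name each tree relative to a larger one.

Let $T$ have scale $j\le L-c$ and root $x$. Using Lemma 8(3), fix a scale-$(j+c)$ tree containing $B_G(x,2^{j+c-2})$, and call it the *parent* of $T$. Sort the trees with a given parent by non-increasing mass. The *rank* of $T$ is its position in this order.

**Claim 9.** *Let $T$ be a tree of $v$ of scale $j\le L-c$. Then its parent is also a tree of $v$, and the rank of $T$ is at most $\omega_{j+2c}(v)/\omega_j(v)$.*

*Proof.* Both the root $x$ of $T$ and $p_{j+c}(v)$ are within distance $2^j$ of $p_j(v)$. As $2^{j+1}\le2^{j+c-2}$, the parent $T'$ contains $p_{j+c}(v)$.

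The trees with parent $T'$ have distinct roots, all lying in $T'$. Under $\mu_{j+c}$, each of these roots carries the mass of its own tree. So the masses of these trees sum to at most $\mu(T')$, and the rank of $T$ is at most $\mu(T')/\mu(T)$. Now apply (3) to $T$ and to $T'$. ∎

**Labels.** The label of $v$ contains its identifier and, for every forest, a bit saying whether that forest includes a tree of $v$. For each tree $T$ of $v$, with scale $j$ and root $x$, it also contains:

- the integer $a_v(T)=\lceil d_T(x,p_j(v))/(\delta2^j)\rceil$;
- a bit saying whether $T$ is marked;
- the address of $p_j(v)$ in the forest of $T$;
- if $j\le L-c$, the rank of $T$ and the number in $\{1,\dots,\tau\}$ of the forest containing its parent;
- if $j>L-c$, the identifier of $x$.

**Claim 10.** *Every label has $\mathrm{poly}(\tau)\cdot L$ bits.*

*Proof.* Let $g_j=\log(\omega_{j+c}(v)/\omega_j(v))$, which is non-negative by (3). By Lemma 5(1) and (3), an address at scale $j$ takes $O(1+g_j)$ bits. By Claim 9, a rank takes $O(1+g_j+g_{j+c})$ bits. The sum of the $g_j$ telescopes within each residue class modulo $c$, so (1) gives
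$$
\sum_{j=0}^{L}g_j\le c\log n+(L+c)\log(\tau+1).
$$
There are at most $\tau$ trees of $v$ per scale. The root identifiers take $O(c\tau\log n)$ bits in total, and the remaining fields take $O(c+\log\tau)$ bits per forest. Finally, $c\le\tau$. ∎

**Claim 11.** *From the labels of $u$ and $v$ one can decide, for every forest, whether $u$ and $v$ have the same tree in it.*

*Proof.* Process the scales from the largest down, considering only forests in which both vertices have a tree. For $j>L-c$, compare the root identifiers. For $j\le L-c$, the two trees coincide exactly when they have the same parent and the same rank. By Claim 9, the parents are trees of $u$ and of $v$ respectively. They coincide exactly when the two labels name the same forest of scale $j+c$, and the test for that forest was positive. ∎

### 3.3 Proof of Theorem 2

The table of $u$ consists of its table from Lemma 5 and its own label. Given the label of $v\ne u$, the source finds all their common trees by Claim 11. For a common tree $T$ of scale $j$, it computes
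$$
U(T)=(1+12\delta)\,\delta2^j\big(a_u(T)+a_v(T)\big)+44\,\delta2^j.
$$
It picks a common tree $T$ minimizing $U(T)$, and writes this choice and both labels in the header. The packet then moves in three stages.

1. It ascends the marked trees of $u$ at scales $\dots,j-2c,j-c$, and reaches $p_j(u)$.
2. It ascends to the root of $T$, and descends to $p_j(v)$.
3. It descends the marked trees of $v$ at scales $j-c,j-2c,\dots$, and reaches $v$.

The two labels contain all the required forest names and addresses.

By Lemma 5(3), a trip at scale $j'$ has length at most $(1+28\delta)2^{j'}\le3\cdot2^{j'}$. Stages 1 and 3 therefore cost at most $6\delta2^j$ each. Stage 2 costs at most $(1+12\delta)\delta2^j(a_u(T)+a_v(T))+32\delta2^j$. Hence the route has length at most $U(T)$.

It remains to exhibit a common tree with small $U$. Let $d=d_G(u,v)$, and choose $j$ with $2^{j-3}<d\le2^{j-2}$. Then $2\le j\le L$. By (2),
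$$
d_G(p_j(u),p_j(v))\le d+4\delta2^j\le2^{j-1}.
$$
Lemma 8(2) gives a common tree $T$ of scale $j$ in which the distances from the two proxies to the root sum to at most $d+6\delta2^j$. Rounding adds at most $2\delta2^j$. Thus
$$
U(T)\le(1+12\delta)(d+8\delta2^j)+44\delta2^j\le(1+12\delta)d+58\delta2^j\le(1+476\delta)d\le(1+\varepsilon)d.
$$

By Lemma 5 and Claim 10, the size is $\mathrm{poly}(\tau)\cdot L=\varepsilon^{-O(r)}\log(n\Phi)$. All masses have $O(kL)$ bits, and every step of the construction takes polynomial time. ∎

## 4 Routing in Many Forests at Once

In this section we prove Lemma 5. A vertex can afford only $\mathrm{poly}(k)$ bits per forest, which causes two difficulties.

First, a vertex cannot store its position on a heavy path. We give the nodes of the path values that change by at most one at each step, and store only the differences.

Second, a vertex cannot store the port of its parent or of its heavy child in each forest. An edge that is long relative to the scale matters to few forests, so we can give it a short index. The index of a short edge is kept in a neighboring cell. Reading that cell costs a detour comparable to the edge itself, so we fetch such indices in batches.

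### 4.1 The Scheme

**Stations.** The *class* of an edge $e$ is $\lfloor\log w(e)\rfloor$. A *station* is a pair $a=(y,i)$ such that $y$ has an incident edge of class $i$. Let $E(a)$ be the set of these edges, and let $D(a)=|E(a)|$. The *cells of $a$* are the cells $(y,e)$ with $e\in E(a)$. By Observation 7, reading one of them costs at most $4\cdot2^i$.

We expand each $F\in\mathcal F$ into a forest $\hat F$. For a vertex $y$ with children in $F$, let $i^*$ be the largest class of an edge from $y$ to a child. Hang from $y$ a path formed by all its stations of class at most $i^*$, in increasing order of class. Every child $z$ of $y$ becomes a child of the station of $y$ that contains the edge $yz$.

For a node $a$ of $\hat F$, let $W(a)\ge1$ be the total mass of the vertices in its subtree. At every non-leaf, choose a child of maximum $W$ as the *heavy* child. The other children are *light*. This partitions $\hat F$ into heavy paths. A light child has at most half the value $W$ of its parent, so a descent enters at most $kL$ light children.

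The *list* of $F$ at a station $a=(y,i)$ orders the edges of $F$ in $E(a)$. The edge from $y$ to its parent comes first, if it lies in $E(a)$. The edges to children follow by non-increasing $W$, with ties broken in favor of the heavy child.

**Ports.** Put $h=\lceil2\log(kL)\rceil$ and $m=k(h+1)$. A scale-$j$ forest is *near* for the station $(y,i)$ if $i\le j\le i+h$, and *far* if $j>i+h$. If $j<i$, its list there is empty. Each station has at most $m$ near forests.

We give the edges of $E(a)$ *indices* $1,\dots,D(a)$. Scan the first entries of all near lists, then their second entries, and so on, giving each new edge the next free index. Any remaining edges come last. Consequently,
$$
\text{the edge at position $\rho$ of a near list has index at most $m\rho$.}\tag{4}
$$
At $y$, the edges of $E(a)$ receive consecutive ports in the order of their indices.

**Positions on a Heavy Path.** Let $a_1,\dots,a_q$ be a heavy path, listed from the top. Put $\ell_s=W(a_s)-W(a_{s+1})$, where $W(a_{q+1})=0$. Let $\sigma_0=0$, and let $\sigma_s=\lceil\log(W(a_1)/\ell_s)\rceil$ for $s\ge1$, with $\sigma_s=\infty$ when $\ell_s=0$. Define
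$$
\kappa_s=\min_{0\le t\le q}\big(\sigma_t+|s-t|\big).
$$
Then $\kappa_0=0$, $\kappa_s\le\sigma_s$ and $|\kappa_s-\kappa_{s-1}|\le1$. We call $\kappa_s-\kappa_{s-1}$ the *increment* of $a_s$. The *position code* of $a_s$ consists of $\kappa_s$ and the number of $t\in\{1,\dots,s\}$ with $\kappa_t=\kappa_s$.

A packet that walks down from $a_1$ and sees the increments can recognize $a_s$ from its position code. It needs only two counters of $O(\log n)$ bits.

**Addresses.** The route in $\hat F$ from a root to $t$ uses an initial segment of each heavy path that it meets. For each of these paths, the address of $t$ gives the position code of the last node used, followed by one instruction:

- *stop*, if that node is $t$;
- *go to the next station*, if the route continues to a light child that is a station;
- *take index $z$*, if the route continues along an edge with list position $\rho$ and index $z\le\rho^2$;
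- *take position $\rho$*, if it continues along an edge with list position $\rho$ and index greater than $\rho^2$.

In the last case $\rho<\sqrt{D(a)}$. If the forest is near, then also $\rho<m$, by (4).

**Records.** For every forest, the table of $y$ says whether $y$ is a root, and holds the increment of the node $y$. In addition, each station $a=(y,i)$ has a *record* containing:

- $i$, $D(a)$, the first port of $E(a)$, and the location of the record of the next station of $y$;
- for every forest, the increment of $a$, whether the parent edge of $y$ lies in $E(a)$, and whether the heavy child of $a$ is a station or a vertex (each where defined);
- for every near forest, the indices of the first $m$ edges of its list.

Let $b=\lceil\log k\rceil$, and order the stations of $y$ by class. The first $b$ records are stored in the table of $y$. For $s>b$, the record of station number $s$ is stored in one cell of station number $s-b$, and its location is the port of that cell. A packet at $y$ can thus read the records one after another, keeping only the current one in its header.

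**Directories.** For every station $a$ and every far forest, we store the indices of the first $\lfloor\sqrt{D(a)}\rfloor$ edges of its list. We reserve one fixed-length slot for each pair of a forest and such a position. The slots are distributed round-robin over the cells of $a$, so the packet can compute which cell to read.

**Batches.** Fix a forest $F$ and a direction, up or down. The *default edge* of a station $a=(y,i)$ is defined as follows.

- Going up, it is the parent edge of $y$, provided this edge lies in $E(a)$.
- Going down, it is the edge to the heavy child of $a$, provided this child is a vertex.

The *default walk* from $a$ follows $F$ to the root when going up, and follows the heavy path when going down.

The *level* of $a$ is the least integer $\lambda\ge0$ with $D(a)\le2^{2^\lambda}$. An index at $a$ fits in $2^\lambda$ bits, and $2^\lambda\le2\log(2D(a))$. There are at most $L$ levels.

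Suppose that $a$ has a default edge and that $F$ is far for $a$. Let $a=a_0,a_1,\dots$ be the stations whose default edges are used by the default walk from $a$, restricted to those that have the same level as $a$ and for which $F$ is far. The *batch* of $a$ is defined as follows.

- If the sequence has at most $2k$ terms, the batch lists the indices of all their default edges.
- Otherwise, choose $s\in\{k+1,\dots,2k\}$ minimizing the class of $a_s$. The batch lists the indices of the default edges of $a_0,\dots,a_{s-1}$.

We reserve one fixed-length slot for each forest and direction. These slots are also distributed round-robin over the cells of $a$.

**Forwarding.** An ascending packet stops if its current vertex is a root. Otherwise it reads records until it finds the station holding the parent edge, and takes that default edge.

A descending packet follows the route in $\hat F$ described by the address, reading the record of each station on it. It moves to the heavy child until it recognizes the position code, and then executes the instruction. The instruction *take position $\rho$* is resolved from the record if the forest is near, and by one directory lookup if it is far.

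It remains to say how the index of a default edge is found. If the forest is near, the index is in the record: the edge has position 1 or 2 in the list, and the record says which. For the far case, the header holds one queue per level. At a station of level $\lambda$, the packet first fetches the batch of the station if queue $\lambda$ is empty. It then removes the first index from the queue and uses it.

All queues are emptied at the start of a trip and whenever the packet enters a light child. We call the part of a trip between two such moments a *run*. Within a run the packet follows a default walk, so each queue supplies exactly the indices that are needed next at its level.

### 4.2 The Analysis

We bound, in turn, the addresses, the memory and the length of a trip.

**Claim 12.** *The address of $t$ has $O(1+\log(\mu_F(T)/\mu_F(t)))$ bits.*

*Proof.* Consider a heavy path $a_1,\dots,a_q$. Since $\sum_s\ell_s=W(a_1)$, we have $\sum_{t=0}^q2^{-\sigma_t}\le2$. Therefore
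$$
\sum_{s=1}^q2^{-\kappa_s}\le\sum_{t=0}^q2^{-\sigma_t}\sum_{s\in\mathbb Z}2^{-|s-t|}\le6.
$$
A value $\kappa$ thus occurs at most $6\cdot2^\kappa$ times, and the position code of $a_s$ has $O(1+\kappa_s)=O(1+\sigma_s)$ bits.

Suppose that the route leaves the path from $a_s$ to a light child $a'$. Then $\ell_s\ge W(a')$, so $\sigma_s\le1+\log(W(a_1)/W(a'))$. If $a'$ is reached by the edge at list position $\rho$, then at least $\rho-1$ children of $a_s$ have value at least $W(a')$. Hence $\rho\le2W(a_1)/W(a')$. The instruction contains at most one integer, which is at most $\rho^2$.

Since $W(a_1)\ge2W(a')$, this heavy path contributes $O(\log(W(a_1)/W(a')))$ bits. The next heavy path starts at $a'$, so these contributions telescope.

On the last heavy path, the route ends at the node $t$, for which $\ell_s=\mu_F(t)$. That path contributes $O(1+\log(W(a_1)/\mu_F(t)))$ bits. Summing proves the claim. ∎

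**Claim 13.** *Tables and headers have $\mathrm{poly}(k)\cdot L$ bits.*

*Proof.* There are $|\mathcal F|=O(kL)$ forests. By (4), a record has $O(kL+m^2\log m)$ bits. This is $\mathrm{poly}(k)\cdot L$, because $m=O(k\log(kL))$.

Consider a cell of a station with $D$ edges. It holds at most one record. Its directory slots take
$$
\big(|\mathcal F|/\sqrt D+1\big)\cdot O(\log 2D)=O(|\mathcal F|+\log n)
$$
bits. Its batch slots take
$$
\big(2|\mathcal F|/D+1\big)\cdot O(k\log2D)=O(k|\mathcal F|+k\log n)
$$
bits. Apart from cells, a table holds $b$ records and $O(1)$ bits per forest. Observation 7 now bounds the tables.

The header holds an address of $O(kL)$ bits, one record, one cell, a constant number of counters, and the queues. Queue $\lambda$ takes $O(k2^\lambda)$ bits. These sizes form a geometric series with sum $O(k\log n)$. ∎

**Claim 14.** *A trip between $x$ and $t$ in a scale-$j$ forest has length at most $(1+\frac{12}{k})\,d+\frac{16}{k}2^j$, where $d=d_T(x,t)$.*

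*Proof.* Apart from detours to read cells, the packet follows the $x$–$t$ path of $T$. We bound the detours.

*Records.* Suppose that the packet leaves $y$ along a path edge $e$ of class $i$. At $y$ it reads only records of stations of class $i'\le i$. Such a record is either in the table of $y$ or in a cell of a station of class at most $i'-b$. Reading it costs at most $4\cdot2^{i'}/k$. Summing over $i'\le i$ gives at most $8w(e)/k$. No record is read at the last vertex of the trip. So records cost at most $8d/k$ in total.

*Batches.* Fix a run and a level. Number consecutively the stations at which the packet uses the queue of this level. Suppose that three consecutive fetches occur at numbers $p<p'<p''$.

By the definition of the batch fetched at $p$, station $p'$ has minimum class in the *window* $p+k+1,\dots,p+2k$. The fetch at $p'$ therefore costs at most $4/k$ times the total weight of the $k$ default edges of this window. Moreover,
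$$
p''\ge p'+k+1>p+2k.
$$
So the packet does traverse every edge of the window, and the next window is disjoint from it.

Each edge of the route belongs to at most one run and one level. Hence all fetches, other than the first and last of each run and level, cost at most $4d/k$ in total.

*Remaining reads.* There are at most $kL+1$ runs, $L$ levels and $kL$ directory lookups. The number of reads not yet counted is at most $2L(kL+1)+kL\le4kL^2$. Each occurs at a station for which the forest is far, and so costs at most $4\cdot2^{j-h}\le4\cdot2^j/(kL)^2$. Together they cost at most $16\cdot2^j/k$. ∎

Claims 12, 13 and 14 prove Lemma 5.

## 5 Tree-Ordered Nets for Minor-Free Graphs

In this section we prove Lemma 4. We use the following properties of the buffered cop decomposition.

**Theorem 15** (Chang, Conroy, Le, Milenković, Solomon and Than [CCLMST24]; see also [CF25]). *Let $G$ be a weighted $K_r$-minor-free graph, and let $\beta>0$. In polynomial time one can partition $V$ into sets, called supernodes, and arrange them as the nodes of a rooted tree, so that the following holds. Here $\mathrm{dom}(\eta)$ is the subgraph induced by $\eta$ and its descendants.*

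1. *The endpoints of every edge lie in the same supernode, or in an ancestor and a descendant.*
2. *Every supernode $\eta$ contains at most $r$ shortest paths of $\mathrm{dom}(\eta)$, such that each vertex of $\eta$ is within distance $\beta$ of their union in $\mathrm{dom}(\eta)$.*
3. *At most $r$ proper ancestors of $\eta$ have an edge to $\mathrm{dom}(\eta)$.*
4. *If a proper ancestor $\eta'$ of $\eta$ has no edge to $\mathrm{dom}(\eta)$, then $d_{\mathrm{dom}(\eta')}(\eta',v)\ge\beta/r$ for every $v\in\mathrm{dom}(\eta)$.*

Write $\eta\to\eta'$ if $\eta'$ is a proper ancestor of $\eta$ with an edge to $\mathrm{dom}(\eta)$. Along any path to the root, these arcs have out-degree at most $r$. Since domains are nested, they also satisfy:

$(*)$ If $a\to b$ and $a'$ lies strictly between $a$ and $b$, then $a'\to b$.

The next bound is known from the study of weak coloring numbers [GKR+18], and was applied to cop decompositions in [Fil24]. We include its short proof.

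**Claim 16.** *Consider a digraph on a linearly ordered set, with all arcs directed upward, that has out-degree at most $p$ and satisfies $(*)$. From any node $a$, at most $\binom{q+p}{p}$ nodes are reachable using at most $q$ arcs.*

*Proof.* We use induction on $p+q$. The claim is trivial if $q=0$ or $a$ has no outgoing arc. Otherwise, let $b$ be the highest out-neighbor of $a$.

By $(*)$, every node of the interval $[a,b)$ has an arc to $b$. The digraph induced on this interval has out-degree at most $p-1$. So at most $\binom{q+p-1}{p-1}$ reachable nodes lie below $b$.

Now take a path from $a$ that ends strictly above $b$, and consider its first arc whose head $b'$ is strictly above $b$. This is not the first arc of the path. Either its tail is $b$, or $b\to b'$ by $(*)$. So the end of the path is reachable from $b$ using at most $q-1$ arcs. Hence at most $\binom{q+p-1}{p}$ reachable nodes lie at or above $b$. The two bounds sum to $\binom{q+p}{p}$. ∎

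*Proof of Lemma 4.* Apply Theorem 15 with $\beta=\Delta/2$, and put $\gamma=\beta/r$. Map each vertex to its supernode. By item 1, this is a tree order. On each path from item 2, choose a maximal set of vertices at pairwise distance greater than $\Delta/2$ along the path. Let $N$ be the union of these sets. Covering follows from item 2 and maximality.

For packing, fix $v$ and let $\eta_v$ be its supernode. Suppose that some path $P$ in $\mathrm{dom}(\eta_0)$, of length at most $\alpha\Delta$, leads from a supernode $\eta_0$ to $v$. We show that $\eta_0$ is reachable from $\eta_v$ using at most $4\alpha r+1$ arcs.

Given $\eta_s$, let $y_s$ be the last vertex of $P$ in $\eta_s$. If $y_s\ne v$, apply Observation 6 to the part of $P$ after $y_s$. This gives a supernode $\eta_{s+1}$ that meets this part and whose domain contains it. It is a proper descendant of $\eta_s$, and the edge of $P$ leaving $y_s$ shows that $\eta_{s+1}\to\eta_s$. The process ends at $\eta_v$.

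Let $\pi_s$ be the length of $P$ up to $y_s$. For $s<t$, the subpath from $y_s$ to $y_t$ lies in $\mathrm{dom}(\eta_s)$. So if $\pi_t-\pi_s<\gamma$, item 4 gives $\eta_t\to\eta_s$.

Group the indices $s$ by the value $\lfloor\pi_s/\gamma\rfloor$. There are at most $2\alpha r+1$ groups, each an interval. At most one arc is needed to cross a group, and one arc leads from a group to the preceding one. In total we use at most $4\alpha r+1$ arcs.

By Claim 16, the number of possible supernodes $\eta_0$ is at most
$$
\binom{\lfloor4\alpha r+1\rfloor+r}{r}\le\big(e(4\alpha+2)\big)^r\le(17\alpha)^r.
$$

Finally, consider one of the at most $r$ paths of such a supernode $\eta_0$. It is a shortest path of $\mathrm{dom}(\eta_0)$. Its vertices within distance $\alpha\Delta$ of $v$ in $\mathrm{dom}(\eta_0)$ therefore lie on a subpath of length at most $2\alpha\Delta$. This subpath contains at most $4\alpha+1$ of the points chosen for that path. The packing number is thus at most $r(4\alpha+1)(17\alpha)^r\le(34\alpha)^{r+1}$. ∎

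## 6 Applications

### 6.1 Planar and Bounded Treewidth Graphs

Planar graphs exclude $K_5$ as a minor, and graphs of treewidth $\mathrm{tw}$ exclude $K_{\mathrm{tw}+2}$. Theorem 2 gives the following.

**Corollary 17.** *With polynomially bounded weights, planar graphs admit routing schemes with stretch $1+\varepsilon$ and size $\mathrm{poly}(1/\varepsilon)\cdot\log n$. Graphs of treewidth $\mathrm{tw}$ admit such schemes with size $\varepsilon^{-O(\mathrm{tw})}\log n$.*

For fixed $\varepsilon$, the planar bound improves that of [Tho04] by a factor of $\log n$. The dependence on $\varepsilon$ is a larger polynomial.

### 6.2 Path-Reporting Distance Oracles

A path-reporting oracle answers a query $(u,v)$ with an approximately shortest walk in $G$.

**Corollary 18.** *For fixed $r$ and $\varepsilon$, every $K_r$-minor-free graph with polynomially bounded weights has a path-reporting oracle with stretch $1+\varepsilon$ that occupies $O(n)$ words. A walk with $s$ edges is reported in time $(s+1)\log^{O(1)}n$.*

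*Proof.* Store all tables and labels, together with the adjacency lists indexed by port. To answer a query, simulate the packet and output its edges, omitting the detours. The packet makes $O(L)$ trips, and each reported edge requires $O(L)$ reads of $O(L)$-bit strings. Choosing the common tree takes $\mathrm{poly}(L)$ time. ∎
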